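\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\def\bbC{{\mathbb C}}
\def\bbP{{\mathbb P}}
\def\bbZ{{\mathbb Z}}
\def\bbL{{\mathbb L}}
\def\cO{{\mathcal O}}
\def\cD{{\mathcal D}}
\def\cM{{\mathcal M}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\gon}{gon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\qmod}{qmod}

\begin{document}
\title[Curves dominated by plane curves and complete intersections]
{Curves dominated by plane curves\\ and complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{14H30, 14H50, 14H60, 14M10, 30F10}
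\keywords{Plane curve, complete intersection, weighted projective curve, vector bundle, first eigenvalue}

\begin{abstract}
We prove that a very general complex curve of genus $g\geq 7000$ is not the image of any smooth plane curve. More precisely, a plane curve of degree $D$ that dominates a very general curve of genus $g$ has geometric genus $O(D^2/g)$, and this order is sharp. A smooth complete intersection curve in $\bbP^N$ can dominate it only if $g\leq(100N)^N$. These statements follow from inequalities, valid for all curves of genus at least two, which involve the first eigenvalue of the Laplacian.

As an application, the description of curves by graded complete intersections, on which the equivariant approach via weighted projective lines rests, cannot reach all curves with a bounded number of generators. We also give consequences for normal hypersurfaces and for modular curves.
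\end{abstract}

\maketitle

\section{Introduction}

A weighted projective line in the sense of Geigle and Lenzing \cite{GL} is governed by its homogeneous coordinate algebra, which is a two-dimensional normal graded complete intersection. Coarsening the grading amounts to an equivariantization of the category of coherent sheaves \cite{CCZ}. Dong, Ruan and Zhang \cite{DRZ} determined the genus and the weights of the weighted projective curves obtained in this way, and proposed to study curves of higher genus by this method. Their examples include elliptic curves, hyperelliptic curves of every genus, and curves attached to Arnold's exceptional unimodal singularities. All of these can be described by graded hypersurface singularities.

It is natural to ask how far descriptions of this kind can go. To be generous, let us allow an arbitrary two-dimensional normal graded complete intersection $R$ in place of the coordinate algebra, and an arbitrary finite morphism $\Proj R\to C$ in place of a quotient by a group. By Lemma \ref{graded} below, the question then takes a classical form: \emph{which curves are dominated by smooth plane curves, or by smooth complete intersection curves in a given $\bbP^N$?} A count of moduli says nothing here, since the degrees are unbounded. Nor can one specialize from the general curve to a particular one, since the covering curve may acquire singularities.

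We work over $\bbC$. A \emph{curve} is smooth, projective and connected, except that plane curves may be singular unless they are called smooth. A variety \emph{dominates} a curve $C$ if it has a non-constant rational map to $C$. A property holds for a \emph{very general} curve of genus $g$ if it holds outside a countable union of proper closed subvarieties of the moduli space $\cM_g$. Our main theorem answers the question for such curves.

\begin{thm}\label{main}
Let $C$ be a very general curve of genus $g\geq 3$.
\begin{itemize}
\item[(1)] If $g\geq 7000$, then no smooth plane curve dominates $C$.
\item[(2)] If an irreducible plane curve of degree $D$ and geometric genus $p$ dominates $C$, then
$$p\leq 70000\,\frac{D^2}{g}.$$
There are such plane curves of arbitrarily large degree with $p\geq D^2/(g+2)$.
\item[(3)] If a smooth complete intersection curve in $\bbP^N$ dominates $C$, then $g\leq(100N)^N$. In particular, $N\geq(1-o(1))\log g/\log\log g$.
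\end{itemize}
The same statements hold for all curves in a non-empty Euclidean open subset of $\cM_g$.
\end{thm}

The obstruction behind this theorem is spectral. To a curve $C$ one attaches its \emph{conformal first eigenvalue} $\Lambda(C)$; see Subsection \ref{eigenvalue}. It satisfies
$$\lambda_1\cdot(g-1)\leq\Lambda(C)\leq 2\gon(C),$$
where $\gon(C)$ is the gonality and $\lambda_1$ is the first non-zero Laplace eigenvalue of any hyperbolic weighted projective curve with underlying curve $C$. Theorem \ref{main} is deduced from the following inequalities, which need no assumption on $C$ beyond its genus.

\begin{thm}\label{spectral}
Let $C$ be a curve of genus $g\geq 2$.
\begin{itemize}
\item[(1)] If an irreducible plane curve of degree $D$ and geometric genus $p$ dominates $C$, then
$$p\leq 2500\,\frac{g\,D^2}{\Lambda(C)^2}.$$
\item[(2)] If a smooth complete intersection curve in $\bbP^N$ dominates $C$, then
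$$\Lambda(C)\leq 19\,N\,g^{1-1/N}.$$
\end{itemize}
\end{thm}

The closest earlier work is the recent preprint \cite{NM}. By studying maps between smooth plane curves, it constructs curves that are not covered by any smooth plane curve, and the first surfaces that are not birational to a normal surface in $\bbP^3$; see \cite{CLM} for constructions in the opposite direction. Thus the existence of curves not dominated by smooth plane curves is known. To our knowledge, the case of very general curves, the genus bound for singular plane curves, and the results in higher codimension are new.

The use of $\lambda_1$ to exclude maps of small degree \emph{from} a curve goes back to Yang and Yau \cite{YY} and Li and Yau \cite{LY}; see \cite{Ab} for modular curves. Here we must exclude maps $f\colon X\to C$ \emph{onto} a curve, with no bound on $\deg f$. We apply to the bundles $f_*\cO_X(e)$ a version of the eigenvalue inequality of Bourguignon, Li and Yau \cite{BLY} and Arezzo, Ghigi and Loi \cite{AGL}, which is uniform in the rank. It shows that the functions on $C$ are ratios of sections of $\cO_X(e)$ for surprisingly small $e$. Classical projective geometry then bounds the genus of $X$.

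We have not optimized the constants. We do not decide whether a very general curve is dominated by a smooth complete intersection of \emph{some} large codimension, nor whether its Jacobian is an isogeny factor of the Jacobian of a smooth plane curve.

Section 2 treats the invariant $\Lambda(C)$ and proves the inequality for vector bundles. In Section 3 we study pull-backs of line bundles under a finite cover, first in general and then for plane curves and complete intersections. Theorems \ref{spectral} and \ref{main} are proved in Section 4. Section 5 contains applications to weighted projective curves, normal hypersurfaces and modular curves.

\section{Vector bundles and the first eigenvalue}

In this section we recall the conformal first eigenvalue and relate it to the number of sections of a vector bundle. Proposition \ref{clifford} is the analytic input to the proof of Theorem \ref{spectral}.

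\subsection{The conformal first eigenvalue}\label{eigenvalue}
The Dirichlet energy $\cD(u)=\int_C du\wedge *du$ of a smooth real function $u$ on a curve $C$ depends only on the complex structure. Let $\nu$ be an absolutely continuous probability measure on $C$, and put $\Var_\nu(u)=\int(u-\int u\,d\nu)^2\,d\nu$. Denote by $\Lambda(C,\nu)$ the largest number such that
\begin{equation}\label{poincare}
4\pi\,\Lambda(C,\nu)\Var_\nu(u)\leq\cD(u)
\end{equation}
for all smooth $u$. By approximation, \eqref{poincare} also holds for Lipschitz $u$. We set
$$\Lambda(C)=\sup_\nu\Lambda(C,\nu).$$
If $\nu$ is the normalized area measure of a smooth conformal metric with area $A$ and first eigenvalue $\lambda_1$, then $\Lambda(C,\nu)=\lambda_1A/4\pi$. In particular $\Lambda(C)>0$.

Suppose that $C$ has genus $g$ and is the compactification of a hyperbolic orbifold of finite area $A$. For instance, $C$ may underlie a weighted projective curve of negative Euler characteristic. Let $\lambda_1$ be the bottom of the non-zero spectrum of the orbifold. Smooth functions on $C$ are bounded and have finite energy, and $A\geq4\pi(g-1)$ by the Gauss--Bonnet formula. Hence
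\begin{equation}\label{orbifold}
\Lambda(C)\geq\frac{\lambda_1A}{4\pi}\geq\lambda_1\cdot(g-1).
\end{equation}

\subsection{Sections of vector bundles}
For a vector bundle $E$ on $C$, let $\mu_{\max}(E)$ be the largest slope $\deg F/\rk F$ of a non-zero subsheaf $F\subseteq E$. For globally generated bundles with stable Gieseker point, the next inequality is the one-dimensional case of the main theorem of \cite{AGL}. We need it for arbitrary bundles. The proof follows the balancing method of \cite{BLY,AGL}, applied to a suitable space of sections.

\begin{prop}\label{clifford}
Let $E$ be a vector bundle on a curve $C$ with $h^0(E)>\rk E$. Then
$$\mu_{\max}(E)\geq\Lambda(C)\Big(1-\frac{\rk E}{h^0(E)}\Big).$$
\end{prop}

\begin{proof}
For a non-zero subspace $V\subseteq H^0(E)$, let $r(V)$ be the rank of the subsheaf generated by $V$. Among the subspaces that minimize $r(V)/\dim V$, choose $V$ of least dimension. Put $m=\dim V$ and $r=r(V)$. Then $r/m\leq\rk E/h^0(E)<1$, and
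\begin{equation}\label{stable}
r(V')>\frac rm\dim V'\quad\text{for all }0\neq V'\subsetneq V.
\end{equation}
Let $F\subseteq E$ be the subsheaf generated by $V$. Its dual is a subbundle of $V^*\otimes\cO_C$, with fibres $W_x\subseteq V^*$ of dimension $r$. Given a Hermitian inner product on $V^*$, let $P_x$ be the orthogonal projection onto $W_x$. Fix a measure $\nu$ as above. We claim that the inner product can be chosen so that
\begin{equation}\label{balanced}
\int_C P_x\,d\nu(x)=\frac rm\,\mathrm{Id}.
\end{equation}

Start with any inner product. For a traceless Hermitian operator $A$ on $V^*$, put
$$\Psi(A)=\int_C\log\det\big(P_xe^A|_{W_x}\big)\,d\nu(x).$$
Let $A\neq0$ have eigenvalues $a_1\geq\cdots\geq a_m$ in an orthonormal eigenbasis, and let $s_1,\dots,s_m$ be the dual basis of $V$. By the Cauchy--Binet formula,
$$\det\big(P_xe^{tA}|_{W_x}\big)=\sum_{|I|=r}|\pi_I(x)|^2e^{ta_I},\qquad a_I=\sum_{i\in I}a_i,$$
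where the $\pi_I(x)$ are the Pl\"ucker coordinates of a unit vector in $\bigwedge^rW_x$. Hence $t\mapsto\Psi(tA)$ is convex, and it vanishes at $t=0$.

Put $r_0=0$, $r_j=r(\langle s_1,\dots,s_j\rangle)$ and $I=\{j\mid r_j>r_{j-1}\}$. The sections $s_i$ with $i\in I$ form a basis of the generic fibre of $F$, so $\pi_I$ has only finitely many zeros. Summation by parts, together with $\sum a_j=0$ and \eqref{stable}, gives
$$a_I=\sum_{j=1}^{m-1}(a_j-a_{j+1})\Big(r_j-\frac{jr}{m}\Big)>0.$$
By dominated convergence, $\lim_{t\to\infty}\Psi(tA)/t\geq a_I>0$. By continuity, convexity along rays and compactness of the unit sphere, $\Psi$ is therefore positive outside some ball. Thus it attains its minimum, say at $A_0$.

The forms $\langle e^A\,\cdot\,,\cdot\,\rangle$ are exactly the inner products with the same volume form as the given one. As a function of these, $\Psi$ changes only by an additive constant when we take $\langle e^{A_0}\,\cdot\,,\cdot\,\rangle$ as the new starting point. So we may assume $A_0=0$. The vanishing of the derivative at $0$ says that $\int\tr(AP_x)\,d\nu=0$ for all traceless Hermitian $A$. This proves \eqref{balanced}.

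Now regard $P$ as a map from $C$ to the Euclidean space of Hermitian operators, with $|A|^2=\tr(AA^*)$. In a local coordinate $z=\xi+i\eta$, the operator $B=\partial P/\partial z$ is the second fundamental form of the holomorphic subbundle $F^*$. The Chern form of $F$ is $\pi^{-1}|B|^2\,d\xi\,d\eta$, and $|\partial_\xi P|^2+|\partial_\eta P|^2=4|B|^2$. Hence $P$ has energy $4\pi\deg F$. On the other hand, $|P_x-\frac rm\mathrm{Id}|^2=r(1-\frac rm)$ for every $x$. Summing \eqref{poincare} over the coordinates of $P$ and using \eqref{balanced}, we obtain
$$\Lambda(C,\nu)\,r\Big(1-\frac rm\Big)\leq\deg F\leq r\,\mu_{\max}(E).$$
It remains to take the supremum over $\nu$.
\end{proof}

Applying the proposition to a pencil of minimal degree, we recover the inequality of Yang and Yau \cite{YY}. Together with the Brill--Noether existence theorem \cite[Chapter V]{ACGH}, it gives
\begin{equation}\label{yangyau}
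\Lambda(C)\leq2\gon(C)\leq g+3.
\end{equation}

\subsection{Curves with large eigenvalue}
Define
$$U_g=\{[C]\in\cM_g\mid\Lambda(C)>0.19\,g\}.$$
The next lemma combines the Kim--Sarnak bound with the known fact that attaching small handles costs little; compare \cite{CE}.

\begin{lem}\label{open}
For every $g\geq3$, the set $U_g$ is non-empty and open in the Euclidean topology.
\end{lem}

\begin{proof}
For two nearby complex structures on the same smooth surface, the Dirichlet energies agree up to a factor close to $1$, uniformly in $u$. Hence $U_g$ is open.

By \cite{Nagura}, for $x\geq25$ there is a prime between $x$ and $6x/5$. Choose a prime $q$ with $10g<q<12g$, and let $C_0$ be the modular curve $X_0(q)$. It has genus $g_0\leq(q+1)/12\leq g$ and orbifold area $\pi(q+1)/3$. By \cite{KS}, we have $\lambda_1\geq975/4096$ for every congruence subgroup of $\mathrm{SL}_2(\bbZ)$. So the normalized area measure $\nu$ satisfies
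$$\Lambda(C_0,\nu)\geq\frac{975}{4096}\cdot\frac{q+1}{12}>0.198\,g.$$

Choose a small coordinate disc $\Delta=\{|z|<1\}$ in $C_0$, and let $\nu'$ be the normalized restriction of $\nu$ to $C_0\setminus\Delta$. Since $\Var_\nu\geq\nu(C_0\setminus\Delta)\Var_{\nu'}$, we can arrange that $\Lambda(C_0,\nu')>0.195\,g$. Replace the disc $\{|z|<\varepsilon\}$ by a Riemann surface of genus $g-g_0$ with one boundary circle. This gives a curve $C$ of genus $g$ which still carries $\nu'$.

For a smooth function $u$ on $C$, let $\tilde u$ be the continuous function on $C_0$ that equals $u$ outside $\Delta$ and is harmonic on $\Delta$. For the $n$-th Fourier mode on $|z|=1$, the least energy of an extension to the annulus $\varepsilon<|z|<1$ is $(1-\varepsilon^{2|n|})/(1+\varepsilon^{2|n|})$ times the energy of its harmonic extension to $\Delta$. Hence $\cD(\tilde u)\leq\frac{1+\varepsilon^2}{1-\varepsilon^2}\cD(u)$, while $\Var_{\nu'}(\tilde u)=\Var_{\nu'}(u)$. For small $\varepsilon$ we get $[C]\in U_g$.
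\end{proof}

\section{Line bundles on finite covers}

Throughout this section, $f\colon X\to C$ is a morphism of curves of degree $d\geq1$, and $C$ has genus $g\geq2$. Given line bundles $L$ on $X$ and $M$ on $C$, we ask when $L^k\otimes f^*M^{-1}$ has a non-zero section. We first show that this happens for small $k$ if $\Lambda(C)$ is large. We then show what such a section implies for plane curves and for complete intersections.

\subsection{Existence of sections}

\begin{prop}\label{key}
Let $L$ be a line bundle on $X$ with $h^0(L)>d$, and let $M$ be a line bundle on $C$. If $k\geq1$ satisfies
$$k\,\Lambda(C)\Big(1-\frac{d}{h^0(L)}\Big)>\deg M+g-1,$$
then $H^0(X,L^k\otimes f^*M^{-1})\neq0$.
\end{prop}

\begin{proof}
The bundle $f_*L$ has rank $d$. By Proposition \ref{clifford}, it contains a semistable subsheaf $F$ of slope $\mu\geq\Lambda(C)(1-d/h^0(L))$. The tensor power $F^{\otimes k}$ is semistable of slope $k\mu$; see \cite[Section 6.4]{Laz}. The multiplication map $F^{\otimes k}\to f_*(L^k)$ is non-zero because $X$ is integral. Its image $G$ therefore has slope at least $k\mu>\deg M+g-1$. By the Riemann--Roch theorem, $G\otimes M^{-1}$ has a non-zero section. The projection formula now gives the claim.
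\end{proof}

\subsection{Plane curves}
The next proposition is proved by the method of Castelnuovo and Halphen, which we apply on the surface $C\times\bbP^1$ over a rational function field.

\begin{prop}\label{castelnuovo}
Suppose that $X$ has genus $p$ and is the normalization of a plane curve $\Gamma$ of degree $D$. If $H^0(X,\cO_X(e_0)\otimes f^*\omega_C^{-1})\neq0$, then
$$p\leq\frac52\,D\Big(e_0+1+\frac{D}{2\gon(C)}\Big).$$
\end{prop}

\begin{proof}
Put $\gamma=\gon(C)$, and note that $\gamma\leq2g-2$. For $e\geq0$ let
$$\rho(e)=h^0(\cO_X(e))-h^0(\cO_X(e-1)).$$
This is the number of conditions that a line section imposes on $H^0(\cO_X(e))$. So $\rho(e)\leq D$ and $\rho(1)\geq2$, and the Riemann--Roch theorem gives
\begin{equation}\label{genus}
\sum_{e\geq0}(D-\rho(e))=p+D-1.
\end{equation}
The monodromy on the $D$ points of a general line section is the full symmetric group \cite[Chapter III]{ACGH}. Hence any $\rho(e)$ of these points impose independent conditions on $H^0(\cO_X(e))$. Multiplying sections, one obtains Castelnuovo's inequality
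\begin{equation}\label{superadditive}
\rho(a+b)\geq\min\{D,\ \rho(a)+\rho(b)-1\};
\end{equation}
see \cite[Chapter III]{Harris}. In particular, $\rho$ is non-decreasing.

We claim that
\begin{equation}\label{claim}
\rho(e_0+e)\geq D/4\quad\text{for some integer }0\leq e\leq D/(2\gamma).
\end{equation}
Granting this, put $n=e_0+e+1$. By \eqref{superadditive} we have $\rho(n)\geq\min\{D,D/4+1\}$, and then $\rho(jn)\geq jD/4$ for $0\leq j\leq4$. So \eqref{genus} yields $p\leq nD(1+\frac34+\frac12+\frac14)$, as required.

To prove \eqref{claim}, choose affine coordinates $t,y$ on $\bbP^2$ such that the common point of the lines $t=\mathrm{const}$ is not on $\Gamma$. Put $K=\bbC(t)$. Then $\bbC(X)=K(y)$ has degree $D$ over $K$. Dehomogenizing, we view sections of $\cO_X(e)$ as elements of $\bbC(X)$. The fibres of $t$ are line sections, so $\rho(e)$ is the dimension of the $K$-span of $H^0(\cO_X(e))$.

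The pair $(f,y)$ defines a closed point $z$ of the surface $S=C_K\times_K\bbP^1_K$. Its residue field is $\bbC(X)$, so it has degree $D$. Let
$$V_e=H^0(S,\omega_C\boxtimes\cO(e))=H^0(C,\omega_C)\otimes_\bbC K[y]_{\leq e},$$
and let $I_e\subseteq V_e$ be the subspace of sections vanishing at $z$. Fix a non-zero section $s$ of $\cO_X(e_0)\otimes f^*\omega_C^{-1}$. The $K$-linear map $\eta\otimes y^i\mapsto s\cdot f^*\eta\cdot y^i$ embeds $V_e/I_e$ into the $K$-span of $H^0(\cO_X(e_0+e))$. Thus
\begin{equation}\label{rank}
\rho(e_0+e)\geq g(e+1)-\dim_KI_e.
\end{equation}
Put $e'=\lfloor D/(4g-4)\rfloor$. If $I_{e'}=0$, then \eqref{rank} gives \eqref{claim} with $e=e'$.

Otherwise, let $Y$ be an integral component, passing through $z$, of the divisor of a non-zero element of $I_{e'}$. Write $\cO_S(Y)=B\boxtimes\cO(\beta)$ and $\alpha=\deg B$. Then $0\leq\beta\leq e'$, and both $B$ and $\omega_C\otimes B^{-1}$ have non-zero sections.

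We check that $\alpha\geq\gamma$. If $\alpha=0$, then $Y$ is the fibre over the image of $z$ in $\bbP^1_K$, whence $\beta=D>e'$, which is impossible. So $\alpha>0$. If also $\beta>0$, write the equation of $Y$ as $\sum b_iy^i$ with $b_i\in H^0(B)$. As $Y$ is integral, the $b_i$ are not all proportional. So $h^0(B)\geq2$, and $\alpha\geq\gamma$ because gonality is unchanged by extending the ground field $\bbC$. If $\beta=0$, then $Y$ is the fibre over the image of $z$ in $C_K$, and $\alpha$ is the degree over $K$ of the compositum $K\cdot\bbC(C)\subseteq\bbC(X)$. Then $C$ is dominated by a curve of gonality at most $\alpha$, and again $\alpha\geq\gamma$.

Now take $e=\lceil D/(2\alpha)\rceil-1\leq D/(2\gamma)$. The intersection number of $Y$ with $\omega_C\boxtimes\cO(e)$ is
$$\alpha e+\beta(2g-2)<\frac D2+\frac D2=\deg z.$$
Hence every element of $I_e$ vanishes on $Y$. By Clifford's theorem,
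$$\dim_KI_e\leq(e+1)\,h^0(\omega_C\otimes B^{-1})\leq(e+1)\Big(g-\frac\alpha2\Big).$$
So \eqref{rank} gives $\rho(e_0+e)\geq(e+1)\alpha/2\geq D/4$, which proves \eqref{claim}.
\end{proof}

\subsection{Complete intersections}
In this subsection, $X\subseteq\bbP^N$ is a smooth complete intersection defined by forms $F_1,\dots,F_{N-1}$ of degrees $d_1\leq\cdots\leq d_{N-1}=D$. We count $\bbP^1$ as a complete intersection in itself. It does not dominate $C$, so $N\geq2$.

The first lemma is an elementary extension argument. For related results on maps from smooth plane curves, see \cite{NM}.

\begin{lem}\label{extension}
Assume that no smooth complete intersection curve in $\bbP^{N-1}$ dominates $C$. Let $M$ be a line bundle of degree $2g+2$ on $C$. Then
$$H^0(X,\cO_X(e)\otimes f^*M^{-1})=0\quad\text{whenever }2e<D.$$
\end{lem}

\begin{proof}
By \cite{SD}, a basis $m_0,\dots,m_r$ of $H^0(M)$ embeds $C$ into $\bbP^r$ as an intersection of quadrics. Suppose that $s$ is a non-zero section of $\cO_X(e)\otimes f^*M^{-1}$ with $2e<D$. Since $X$ is projectively normal, each $s\cdot f^*m_j$ is the restriction of a form $A_j$ of degree $e$. If $Q$ is a quadric containing $C$, then $Q(A_0,\dots,A_r)$ vanishes on $X$. Its degree is less than that of $F_{N-1}$, so it lies in the ideal $(F_1,\dots,F_{N-2})$.

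Let $\Sigma\subseteq\bbP^N$ be the surface defined by this ideal. It is smooth along its ample divisor $X$, so its singular locus is finite. Being a complete intersection, $\Sigma$ is then normal and irreducible. The forms $A_j$ define a rational map $\Sigma\dashrightarrow C$ that extends $f$, and so is not constant. Its restriction to a general hyperplane section of $\Sigma$ is not constant either. But that section is a smooth complete intersection curve in $\bbP^{N-1}$, a contradiction.
\end{proof}

\begin{lem}\label{count}
Let $k\geq1$ and $e=\lfloor(D-1)/(2k)\rfloor$. Then
$$\frac{d}{h^0(\cO_X(e))}<\frac{(N-1)\,N!\,(2k)^N}{2g-2}.$$
\end{lem}

\begin{proof}
The Hilbert series of $X$ is $\prod_i(1-T^{d_i})/(1-T)^{N+1}$. Hence $h^0(\cO_X(e))$ is the number of $a\in\bbZ_{\geq0}^N$ with $\sum a_i\leq e$ and $a_i<d_i$ for $i<N$. Since $e+1\geq D/(2k)$, the cubes $a+[0,1)^N$ cover the simplex
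$$y_i\geq0,\qquad\frac{y_1}{d_1}+\cdots+\frac{y_{N-1}}{d_{N-1}}+\frac{y_N}{D}<\frac1{2k}.$$
Comparing volumes, we get $h^0(\cO_X(e))\geq D\prod_id_i/(N!\,(2k)^N)$. On the other hand, the Riemann--Hurwitz and adjunction formulas give
$$d(2g-2)\leq\Big(\sum_id_i-N-1\Big)\prod_id_i<(N-1)\,D\prod_id_i.$$
The lemma follows on dividing.
\end{proof}

\section{Proof of the main results}

We now combine the results of Section 3. We abbreviate $\Lambda=\Lambda(C)$.

\subsection{Proof of Theorem \ref{spectral}(1)}
We always have $p<D^2/2$. If $g=2$, then $\Lambda\leq5$ by \eqref{yangyau}, and there is nothing to prove. So assume $g\geq3$. Then $\Lambda\leq g+3\leq2g$.

Let $X$ be the normalization of the plane curve, and let $f\colon X\to C$ have degree $d\geq1$. By the Riemann--Hurwitz formula,
\begin{equation}\label{hurwitz}
d\leq\frac{p-1}{g-1}\leq\frac{3p}{2g}<\frac{D^2}{4}.
\end{equation}
Put $e=\lfloor2\sqrt d\rfloor$. Then $e<D$, so $h^0(\cO_X(e))\geq(e+1)(e+2)/2>2d$. Put $k=\lfloor6(g-1)/\Lambda\rfloor+1$. Then $k\Lambda/2>3g-3$, and $k\leq7g/\Lambda$ by \eqref{yangyau}.

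By Proposition \ref{key}, applied to $L=\cO_X(e)$ and $M=\omega_C$, the hypothesis of Proposition \ref{castelnuovo} holds with $e_0=ke$. Moreover,
$$e_0+1\leq\frac{14g\sqrt d}{\Lambda}+\frac{2g}{\Lambda}\leq\frac{16g\sqrt d}{\Lambda}.$$
Set $u=D\sqrt g/\Lambda$. Proposition \ref{castelnuovo}, together with \eqref{yangyau} and \eqref{hurwitz}, gives
$$p\leq\frac{40\,gD\sqrt d}{\Lambda}+\frac{5D^2}{2\Lambda}\leq49\,u\sqrt p+5u^2.$$
This forces $\sqrt p\leq50u$, which is the desired inequality. \qed

\subsection{Proof of Theorem \ref{spectral}(2)}
We first show that
\begin{equation}\label{all k}
k\,\Lambda\Big(1-\frac{(N-1)\,N!\,(2k)^N}{2g-2}\Big)\leq3g+1\quad\text{for all }k\geq1.
\end{equation}
The left side decreases as $N$ grows. So we may assume that $N$ is the least integer such that a smooth complete intersection curve $X\subseteq\bbP^N$ dominates $C$. Let $D$ be the largest degree of its defining equations.

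Suppose that \eqref{all k} fails for some $k$. Put $e=\lfloor(D-1)/(2k)\rfloor$, and let $M$ have degree $2g+2$. By Lemma \ref{count}, the hypotheses of Proposition \ref{key} hold for $L=\cO_X(e)$. Hence $\cO_X(ke)\otimes f^*M^{-1}$ has a non-zero section. As $2ke<D$, this contradicts Lemma \ref{extension}. So \eqref{all k} holds.

Now take $k=\lfloor(6g+2)/\Lambda\rfloor+1$. Then $k\Lambda>6g+2$, so the bracket in \eqref{all k} is less than $1/2$. That is, $g-1<(N-1)\,N!\,(2k)^N$, and therefore $g\leq(2kN)^N$. By \eqref{yangyau} we have $k\leq(7g+5)/\Lambda$. It follows that
$$g^{1/N}\leq\frac{N(14g+10)}{\Lambda}\leq\frac{19\,Ng}{\Lambda},$$
as claimed. \qed

\subsection{Proof of Theorem \ref{main}}
First let $[C]\in U_g$, so that $\Lambda>0.19\,g$. If $g\geq7000$, then
$$24\,\Lambda\Big(1-\frac{2304}{g-1}\Big)>4.56\cdot0.67\,g>3g+1.$$
Thus \eqref{all k} fails for $N=2$ and $k=24$, which proves (1). The upper bound in (2) follows from Theorem \ref{spectral}(1), since $2500/0.19^2<70000$. Theorem \ref{spectral}(2) gives $g^{1/N}\leq100N$, which is (3).

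Next we pass to very general curves. Fix the degree $d$ of the cover. Fix also either the degree and geometric genus of the plane curve, or the dimension $N$ and the multidegree of the complete intersection. The curves of genus $g$ that admit a cover with these data form a constructible subset of $\cM_g$, since the covers are parametrized by a scheme of finite type. If the data violate one of the statements just proved, this subset misses $U_g$. As $\cM_g$ is irreducible, Lemma \ref{open} shows that the subset is not Zariski dense. There are only countably many choices of data, so the statements hold for a very general curve.

It remains to construct the curves in the second half of (2). This can be done for every $C$. Embed $C$ into $\bbP^3$ by a general line bundle of degree $g+3$, and project from a general point of $C$. We obtain a birational plane model $\Gamma_0$ of degree $g+2$. Choose general coordinates, so that the coordinate triangle meets $\Gamma_0$ transversally in $3(g+2)$ smooth points. For $m\geq2$, let $\Gamma$ be the inverse image of $\Gamma_0$ under $(x_0:x_1:x_2)\mapsto(x_0^m:x_1^m:x_2^m)$. It has degree $D=m(g+2)$.

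The normalization of $\Gamma$ is a $(\bbZ/m\bbZ)^2$-cover of $C$, branched with index $m$ over the $3(g+2)$ points. It is connected, because the inertia groups generate $(\bbZ/m\bbZ)^2$. Its genus $p$ satisfies
$$2p-2=m^2(2g-2)+3(g+2)\,m(m-1)\geq2m^2(g+2).$$
Hence $p\geq D^2/(g+2)$. \qed

\section{Applications}

In this section we return to graded algebras and weighted projective curves. We then draw consequences for birational models in higher dimension, and give explicit examples among modular curves.

\subsection{Graded complete intersections and weighted projective curves}
By a \emph{normal graded complete intersection on $N+1$ generators} we mean a two-dimensional normal domain
$$R=\bbC[x_0,\dots,x_N]/(F_1,\dots,F_{N-1}),$$
where the $x_i$ have positive degrees $w_i$ and the $F_j$ are homogeneous. The following covering trick is standard.

\begin{lem}\label{graded}
For such an algebra $R$, the curve $\Proj R$ is dominated by a smooth complete intersection curve in $\bbP^N$.
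\end{lem}

\begin{proof}
Consider tuples $G=(G_0,\dots,G_N)$ of forms of degrees $w_0,\dots,w_N$ in the variables $y_0,\dots,y_N$. The evaluation map $(G,y)\mapsto G(y)$ is smooth wherever $y\neq0$, and $\Spec R\setminus\{0\}$ is a smooth surface. By generic smoothness, $G^{-1}(\Spec R\setminus\{0\})$ is a smooth surface for general $G$. A general $G$ also satisfies $G^{-1}(0)=\{0\}$, and so is finite and surjective. Hence the forms $F_j(G_0,\dots,G_N)$ define a smooth complete intersection curve that maps onto $\Proj R$.
\end{proof}

\begin{cor}\label{algebra}
Let $R$ be a normal graded complete intersection on $N+1$ generators. Let $\mathbf Y$ be a weighted projective curve whose underlying curve $\mathbb Y$ has genus $g\geq3$ and is dominated by $\Proj R$.
\begin{itemize}
\item[(1)] The first eigenvalue of the hyperbolic orbifold $\mathbf Y$ satisfies
$$\lambda_1\cdot|\chi_{\mathbf Y}|\leq38\,N\,g^{1-1/N},$$
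where $\chi_{\mathbf Y}$ is the orbifold Euler characteristic.
\item[(2)] If $\mathbb Y$ is very general, then $g\leq(100N)^N$. If moreover $R$ is a hypersurface, then $g<7000$.
\end{itemize}
\end{cor}

\begin{proof}
The orbifold has area $2\pi|\chi_{\mathbf Y}|$. Now combine Lemma \ref{graded} with \eqref{orbifold} and Theorems \ref{spectral} and \ref{main}.
\end{proof}

Consider a weighted projective line with $t\geq3$ weights, coordinate algebra $S$ and grading group $\bbL$. With the grading by $\bbL$ modulo torsion, $S$ is a normal graded complete intersection on $t$ generators. For a finite subgroup $H\subseteq\bbL$, the equivariant category studied in \cite{DRZ} is $\qmod^{\bbL/H}S$, by \cite[Proposition 5.2 and Corollary 4.4]{CCZ}. Its underlying curve is a quotient of $\Proj S$. So Corollary \ref{algebra} applies, with $N=t-1$, to every curve of genus at least $3$ dominated by one of these. By part (2), no other class of normal graded complete intersections on a bounded number of generators can describe all curves either.

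\subsection{Relation to normal hypersurfaces}
Every variety is birational to a hypersurface. The next result shows that all such models can be forced to be very singular in codimension one.

\begin{cor}\label{normal}
Let $C$ be a very general curve of genus $g\geq3$, and let $Z$ be an irreducible variety that dominates $C$, for example $Z=C\times\bbP^n$.
\begin{itemize}
\item[(1)] If $Z$ is birational to a hypersurface of degree $D$, then a general plane section of this hypersurface has geometric genus at most $70000\,D^2/g$.
\item[(2)] If $g\geq7000$, then $Z$ is not birational to a normal hypersurface.
\item[(3)] If $g>(100(c+1))^{c+1}$, then $Z$ is not birational to a normal complete intersection of codimension at most $c$ in a projective space.
\end{itemize}
\end{cor}

\begin{proof}
A general linear curve section of a projective model of $Z$ is irreducible and passes through two general points. Hence it dominates $C$. If the model is a normal complete intersection of codimension $c'$, then this section is a smooth complete intersection curve in $\bbP^{c'+1}$. Apply Theorem \ref{main}.
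\end{proof}

\subsection{Relation to modular curves}
Anni, Assaf and Lorenzo Garc\'ia \cite{AAL} proved that only finitely many modular curves have a smooth plane model. The genus remains bounded if one asks only for domination by a smooth plane curve.

\begin{cor}\label{modular}
Let $C$ be the modular curve of a congruence subgroup of $\mathrm{SL}_2(\bbZ)$, and let $g$ be its genus. If a smooth plane curve dominates $C$, then $g<7000$. If a smooth complete intersection curve in $\bbP^N$ dominates $C$, then $g\leq(100N)^N$.
\end{cor}

\begin{proof}
We may assume $g\geq5$. By \cite{KS} and \eqref{orbifold}, we have $\Lambda(C)\geq\frac{975}{4096}(g-1)>0.19\,g$. So $[C]\in U_g$, and the proof of Theorem \ref{main} applies.
\end{proof}

For example, $X_0(q)$ has genus at least $(q-13)/12$ when $q$ is prime. Hence, for every prime $q>85000$, it is a curve over $\mathbb Q$ that is not the image of any smooth plane curve over $\bbC$.

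\end{document}
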